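# Relative hyperbolicity and Floyd boundaries: a sharp distortion threshold and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gerasimov and Potyagailo proved that relative hyperbolicity pulls back along maps of polynomial distortion. Mackay and Sisto extended this to subexponential distortion. We prove that an exponential bound at a *single scale* is enough, and that our threshold is in general optimal up to a multiplicative constant. The map need not be a coarse embedding. We also construct a finitely generated group that has non-trivial Floyd boundary, even for an exponential Floyd function, but is not relatively hyperbolic. This answers a question of Olshanskii, Osin and Sapir.

## 1. Introduction

Let $G$ be a finitely generated group, hyperbolic relative to a finite, possibly empty, family of infinite subgroups $P_j$. Let $\overline G=G\sqcup\partial G$ be its compactification by the Bowditch boundary. Let $H$ be a finitely generated group with a word metric $d_H$. The *distortion* of a Lipschitz map $\varphi:H\to G$ is

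$$\Delta_\varphi(t)=\sup\{d_H(x,y): d(\varphi x,\varphi y)\le t\}\in[0,\infty].$$

### Previous results

Gerasimov and Potyagailo [GP1, Theorems B and C] proved that if $\Delta_\varphi$ is bounded by a polynomial, then $H$ is hyperbolic relative to subgroups that map close to peripheral cosets of $G$, and $\varphi$ induces a map of boundaries. For linear distortion, the statement about subgroups also follows from [Dr, BDM].

The strongest earlier extension we know is due to Mackay and Sisto [MS, §4]. They assume $\log\Delta_\varphi(t)=o(t)$, and they also show that subexponentially distorted subgroups are relatively quasiconvex. The estimates for distorted paths in [GP1, §5] and [GP2, §2] assume $\sum_n\Delta(2n+1)f(n)<\infty$ for a Floyd function $f$, which permits small exponentials. All these hypotheses bound the distortion at every scale.

The method of [GP1] obtains the boundary of $H$ as a quotient of its Floyd boundary. Olshanskii, Osin and Sapir [OOS, Problem 7.11] asked whether a non-trivial Floyd boundary by itself implies relative hyperbolicity. Levcovitz [Le] proved that thick groups are not counterexamples. Das and Mj [DM] found a non-relatively hyperbolic group with a weaker separation property, and Yang [Y] studied equivalent forms of the question. To our knowledge it has remained open.

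### New results

To state a sharp bound we allow more general metrics on $G$. Let $G$ act properly and cocompactly by isometries on a proper geodesic space $(X,d)$, for example a Cayley graph. Suppose a base point has trivial stabiliser, and identify $G$ with its orbit. Write $|x|=d(1,x)$.

A *Floyd function* is a non-increasing integrable function $f:[0,\infty)\to(0,\infty)$ with $f(t)\le Kf(t+1)$ for some $K$. The *Floyd distance* $\delta_f(x,y)$ is the infimum of $\int_\gamma f(|z|)\,ds$ over paths $\gamma$ from $x$ to $y$. On a Cayley graph this is bi-Lipschitz equivalent to the usual definition. The completion of $(G,\delta_f)$ is compact, and the added points form the *Floyd boundary*.

Call $f$ *admissible* if the Floyd map exists, that is, if the inclusion $(G,\delta_f)\to\overline G$ is uniformly continuous. For every Cayley graph of $G$, some function $f(t)=\lambda^t$ with $0<\lambda<1$ is admissible [Ge2].

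**Theorem 1.** *Fix $G$, $\{P_j\}$, $X$, an admissible $f$, and $L>0$. There are $c>0$ and $n_0$ with the following property. Let $H$ be any finitely generated group and $\varphi:H\to G$ any $L$-Lipschitz map such that*

$$\Delta_\varphi(2n)\,f(n)\le c\quad\text{for at least one } n\ge n_0. \tag{1}$$

*Then:*

*(a) $H$ is hyperbolic relative to a finite family of subgroups $Q_i$, where the empty family and the family $\{H\}$ are allowed. The map $\varphi$ extends continuously to $\overline H\to\overline G$, sending boundary points to boundary points and parabolic points to parabolic points.*

*(b) Each set $\varphi(hQ_i)$, $h\in H$, lies in a uniformly bounded neighbourhood of the coset $gP_j$ corresponding to the image parabolic point.*

*(c) The set $\varphi(H)$ is relatively quasiconvex in $G$.*

Taking $f(t)=\lambda^t$ and $\mu=\lambda^{-1/2}$ gives the following corollary. It contains Theorems B and C of [GP1] and the group case of the result of [MS].

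**Corollary 2.** *For every word metric on $G$ there is $\mu>1$, independent of $H$ and $\varphi$, such that (a)–(c) hold for every Lipschitz map with $\liminf_{t\to\infty}\mu^{-t}\Delta_\varphi(t)=0$.*

Condition (1) does not force $\varphi$ to be a coarse embedding. For example, map $\mathbb Z$ into $\mathbb Z^2<\mathbb Z^2*\mathbb Z$ as two parallel rays joined by a perpendicular segment of length $3n$. Then $\Delta_\varphi(2n)=2n$ and $\Delta_\varphi(3n)=\infty$.

Theorem 1 applies whenever $\Delta_\varphi(2n)=o(1/f(n))$ along a sequence tending to infinity. One cannot replace $o$ by $O$, even by assuming the bound at every scale.

**Proposition 3.** *There are $G$, $X$, an admissible $f$ and a Lipschitz map $\varphi:\mathbb Z^2\to G$ with $\sup_n\Delta_\varphi(2n)f(n)<\infty$ for which (a) fails.*

Our second theorem answers the question of Olshanskii, Osin and Sapir.

**Theorem 4.** *There is a finitely generated one-ended group $\Gamma$ with the following properties.*

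*(a) $\Gamma$ is not hyperbolic relative to any finite family of proper subgroups.*

*(b) For every finite generating set there is $\lambda\in(0,1)$ such that the Floyd boundary of $\Gamma$ is uncountable for every Floyd function with $f(t)\ge\mathrm{const}\cdot\lambda^t$. This includes $f(t)=(1+t)^{-2}$.*

The group $\Gamma$ has torsion and is given by infinitely many relations. We do not settle the question for torsion-free or finitely presented groups.

## 2. Background

An action on a compact metrisable space is a *convergence action* if every sequence of distinct group elements has a subsequence $g_i$, and points $a,b$, such that $g_i\to a$ uniformly on compact sets missing $b$. Then also $g_i^{-1}\to b$ uniformly on compact sets missing $a$.

A point $\xi$ is *conical* if there are distinct elements $g_i$ and points $a\ne a'$ such that $g_i\xi\to a'$ and $g_ix\to a$ for all $x\neq\xi$. A point is *parabolic* if it is the only limit point of its stabiliser.

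A *Bowditch compactification* of an infinite finitely generated group $\Lambda$ is a compact metrisable space $\overline\Lambda$ with the following properties. It contains $\Lambda$ as a dense set of isolated points, and left multiplication extends to a convergence action that is cocompact on pairs of distinct points. We use two published facts.

**(F1)** A relatively hyperbolic group together with its Bowditch boundary is a Bowditch compactification. The stabilisers of parabolic points are the conjugates of the infinite peripheral subgroups. See [Ge2] and [GP1, §3.1].

**(F2)** In any Bowditch compactification, every boundary point is conical or parabolic, and there are finitely many orbits of parabolic points. The stabiliser of a parabolic point $\xi$ acts cocompactly on $\overline\Lambda\setminus\{\xi\}$ and is quasiconvex in the Cayley graph. The group is hyperbolic relative to the stabilisers of orbit representatives of the parabolic points. See [Ge1, Main Theorem], [Ya] and [GP1, §3.2].

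In Sections 2–4 we assume that $G$ and $H$ are infinite. The other cases of Theorem 1 are trivial, because (1) makes $\varphi$ finite-to-one.

Fix a metric $\rho$ inducing the topology of $\overline G$. For $v\in G$ put $\rho_v(x,y)=\rho(v^{-1}x,v^{-1}y)$. By admissibility, for each $\eta>0$ there is $\kappa(\eta)>0$ such that, for $x,y\in G$,

$$\rho(x,y)\ge\eta\ \Longrightarrow\ \delta_f(x,y)\ge\kappa(\eta). \tag{2}$$

A geodesic at distance $r$ from $1$ has Floyd length at most $\int_{\mathbb R}f(\max\{r,|t|/2\})\,dt$, which tends to $0$ as $r\to\infty$. This is Karlsson's lemma [Ka]. So there is $V(\eta)$ such that, if $\rho(x,y)\ge\eta$, every geodesic from $x$ to $y$ passes within $V(\eta)$ of $1$. In particular,

$$\rho(x,y)\ge\eta\ \Longrightarrow\ d(x,y)\ge |x|+|y|-2V(\eta). \tag{3}$$

By cocompactness on pairs, we can fix $\varepsilon>0$ such that any distinct $x,y\in\overline G$ satisfy $\rho_v(x,y)>\varepsilon$ for some $v$. Following the idea of visible quasiconvexity in [GP2], for $A\subset\overline G$ define

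$$\operatorname{Hull}A=\{v\in G:\rho_v(x,y)>\varepsilon\text{ for some }x,y\in A\}.$$

This construction is $G$-equivariant. By (3), finite subsets of $G$ have finite hulls.

**Lemma 5.**

*(i) For every $\eta>0$ there is $R(\eta)$ such that $\rho_u(x,y)\ge\eta$ implies $d(u,\operatorname{Hull}\{x,y\})\le R(\eta)$.*

*(ii) If $\xi$ is conical and $x\ne\xi$, then $\operatorname{Hull}\{x,\xi\}$ contains a sequence converging to $\xi$.*

*Proof.* (i) We may assume $u=1$. The compact set $\{\rho\ge\eta\}\subset\overline G\times\overline G$ is covered by finitely many of the open sets $\{\rho_v>\varepsilon\}$.

(ii) Take $g_i,a,a'$ as in the definition of a conical point. Choose $w\in G$ with $\rho_w(a,a')>\varepsilon$. Then $g_i^{-1}w\in\operatorname{Hull}\{x,\xi\}$ for large $i$. A convergence subsequence of $(g_i)$ has attracting point $a\in\partial G$ and repelling point $\xi$. Along it, $g_i^{-1}w\to\xi$. ∎

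From now on put $R=R(\varepsilon/2)$.

## 3. Stability of paths from one scale

We adapt the farthest-point proof of the Morse lemma. The difficulty is that hulls have arbitrarily large gaps along peripheral cosets. The next lemma shows that, when the steps of a path are visually small, one can still move a controlled distance within its hull.

**Lemma 6.** *There are $\theta\in(0,\varepsilon/2]$ and $R'$ with the following property. Let $A=(a_0,\dots,a_m)$ be a sequence in $G$ with $\rho(a_i,a_{i+1})\le\theta$ for all $i$ and $\operatorname{diam}_\rho A>\varepsilon$. Then for every $p\in A$ there is $w\in\operatorname{Hull}A$ with*

$$2V(\varepsilon/8)<|w|\le R'\qquad\text{and}\qquad\rho(w,p)>\varepsilon/4.$$

*Proof.* Otherwise, for all large $k$ there is a counterexample $(A_k,p_k)$ for $\theta=1/k$ and $R'=k$. Pass to a subsequence such that $p_k\to p$ and $A_k\to A_\infty$ in the Hausdorff topology of $\overline G$. The compact set $A_\infty$ is connected, contains $p$, and has diameter at least $\varepsilon$. So $\rho(p,\cdot)$ takes every value in $[0,\varepsilon/2]$ on $A_\infty$.

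By (F2), only countably many points of $\overline G$ are not conical. Hence there is a conical point $\xi\in A_\infty$ with $\rho(p,\xi)>\varepsilon/4$. Lemma 5(ii) gives $w\in G$ with

$$\rho_w(p,\xi)>\varepsilon,\qquad \rho(w,p)>\varepsilon/4,\qquad |w|>2V(\varepsilon/8).$$

For large $k$ we then have $w\in\operatorname{Hull}A_k$, $\rho(w,p_k)>\varepsilon/4$ and $|w|\le k$. This is a contradiction. ∎

Given $L$, define

$$r=L+2V(\theta)+1,\qquad E=r+R,\qquad J=E+R',$$

$$n_0=J+r,\qquad c=\frac{\kappa(\varepsilon/8)}{2LK^{J+L+1}}.$$

These are the constants $n_0$ and $c$ of Theorem 1.

**Proposition 7.** *Let $n\ge n_0$ and $D=n-J$. Let $A=(a_0,\dots,a_m)$ be a sequence in $G$ with $d(a_i,a_{i+1})\le L$ for all $i$. Suppose that*

$$d(a_i,a_j)\le 2n\ \Longrightarrow\ |i-j|\,f(n)\le c.$$

*Then $\operatorname{Hull}A$ lies in the $D$-neighbourhood of $A$.*

*Proof.* Let $\operatorname{depth}A$ be the maximum of $d(v,A)$ over $v\in\operatorname{Hull}A$, or $0$ if the hull is empty. By (3),

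$$d(v,A)\ge r\ \Longrightarrow\ \rho_v(a_i,a_{i+1})<\theta\ \text{ for all } i. \tag{4}$$

*Step 1: adding a term increases the depth by at most $E$.* Let $A'$ be $A$ without its last term. Let $v\in\operatorname{Hull}A$, and suppose $d(v,A)\ge r$. By (4), $\operatorname{diam}_{\rho_v}A'>\varepsilon-\theta\ge\varepsilon/2$. By Lemma 5(i), $v$ is within $R$ of $\operatorname{Hull}A'$. Thus every $v\in\operatorname{Hull}A$ satisfies

$$d(v,A)\le\max\{r,\ R+\operatorname{depth}A'\}\le E+\operatorname{depth}A'.$$

*Step 2: two nearby terms that are visually separated.* Suppose $\operatorname{depth}A>D$. Replace $A$ by its shortest initial segment of depth greater than $D$. By Step 1, its depth $t$ satisfies $r\le D<t\le D+E$.

Translate $A$ so that the depth is attained at $1\in\operatorname{Hull}A$. Then every term has $|a_i|\ge t$, and some term $p$ has $|p|=t$. By (4), Lemma 6 applies; let $w$ be the point it gives. Since $w\in\operatorname{Hull}A$, some term $q$ has $d(w,q)\le t$.

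If $\rho(w,q)\ge\varepsilon/8$, then (3) gives

$$d(w,q)\ge|w|+|q|-2V(\varepsilon/8)>t,$$

which is false. So $\rho(w,q)<\varepsilon/8$, and therefore $\rho(p,q)>\varepsilon/8$. Also

$$d(p,q)\le |p|+|w|+d(w,q)\le 2t+R'\le 2n.$$

*Step 3: the Floyd length.* Write $p=a_i$ and $q=a_j$. By hypothesis, $|i-j|f(n)\le c$. Join consecutive terms between $p$ and $q$ by geodesics. The resulting path has length at most $L|i-j|$, and its distance from $1$ is at least $t-L\ge n-J-L\geq 0$. By (2),

$$\kappa(\varepsilon/8)\le L|i-j|\,f(n-J-L)\le LK^{J+L+1}\,|i-j|\,f(n)\le\tfrac12\kappa(\varepsilon/8).$$

This is a contradiction. ∎

## 4. Proofs of Theorem 1 and Proposition 3

Assume (1). Put $D=n-J$ and $M=\Delta_\varphi(2n)<\infty$. Since $2D+R\le 2n$,

$$d(\varphi x,\varphi y)\le 2D+R\ \Longrightarrow\ d_H(x,y)\le M. \tag{5}$$

We regard geodesics of $H$ as sequences of vertices, and write $N_D$ for the closed $D$-neighbourhood. Proposition 7 gives

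$$\operatorname{Hull}\{\varphi x,\varphi y\}\subset N_D(\varphi(\gamma))\quad\text{for every geodesic $\gamma$ in $H$ from $x$ to $y$.} \tag{6}$$

The proof in [GP1] uses a map between Floyd completions, which our hypothesis does not directly provide. Instead we build a uniform structure on $H$, in the spirit of [Ge2]. As in [GP1], we obtain $H$-invariance by using all translates of $\varphi$.

### 4.1. The compactification

Put $\Sigma(x,x)=\emptyset$. For distinct $x,y\in H$ put

$$\Sigma(x,y)=\{x,y\}\cup\bigl\{g\in H:\ \varphi(hg)\in N_D\bigl(\operatorname{Hull}\{\varphi(hx),\varphi(hy)\}\bigr)\text{ for some }h\in H\bigr\}.$$

Then $\Sigma(x,y)=\Sigma(y,x)$, and $\Sigma(kx,ky)=k\Sigma(x,y)$ for $k\in H$.

**Lemma 8.** *Let $x,y,z\in H$.*

*(i) $\Sigma(x,y)$ lies in the $M$-neighbourhood of every geodesic from $x$ to $y$.*

*(ii) $\Sigma(x,y)$ lies in the $M$-neighbourhood of $\Sigma(x,z)\cup\Sigma(z,y)$.*

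*Proof.* Both statements are clear for the elements $x$ and $y$. For any other $g\in\Sigma(x,y)$, choose $h\in H$ and $v\in\operatorname{Hull}\{\varphi(hx),\varphi(hy)\}$ with $d(\varphi(hg),v)\le D$.

(i) Let $\gamma$ be a geodesic from $x$ to $y$. By (6) applied to $h\gamma$, some $g'\in\gamma$ has $d(v,\varphi(hg'))\le D$. By (5), $d_H(g,g')\le M$.

(ii) After interchanging $x$ and $y$ if necessary, $\rho_v(\varphi(hx),\varphi(hz))\ge\varepsilon/2$. So some $v'\in\operatorname{Hull}\{\varphi(hx),\varphi(hz)\}$ has $d(v,v')\le R$. By (6), some $g'\in H$ has $d(v',\varphi(hg'))\le D$. Then $g'\in\Sigma(x,z)$, and (5) gives $d_H(g,g')\le M$. ∎

Write $|g|$ also for word length in $H$. For integers $m\ge0$ put

$$U_m=\{(x,y)\in H\times H:\ |g|>m\text{ for all }g\in\Sigma(x,y)\}.$$

These sets are symmetric and decreasing, and their intersection is the diagonal. By Lemma 8(ii), $U_{m+M}\circ U_{m+M}\subset U_m$. They therefore form a base of a metrisable uniform structure. Let $\overline H$ be its completion.

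Each $x\in H$ is isolated, because $(x,y)\in U_{|x|}$ implies $y=x$. Since $gU_{m+|g|}\subset U_m$, left multiplication extends to an action on $\overline H$ by homeomorphisms. By Lemma 8(i),

$$\text{if some geodesic from $x$ to $y$ misses $N_{m+M}(1)$, then }(x,y)\in U_m. \tag{7}$$

*Compactness.* Follow a geodesic from $x$ towards $1$. By (7), every $x\in H$ is $U_m$-close to a point of the finite ball $N_{m+M+1}(1)$. So $H$ is totally bounded and $\overline H$ is compact.

*The convergence property.* Given distinct $g_i\in H$, pass to a subsequence with $g_i\to a$ and $g_i^{-1}\to b$ in $\overline H$. Let $Y$ be an open set whose closure misses $b$. There is $m$ such that $(g_i^{-1},x)\notin U_m$ for all large $i$ and all $x\in Y\cap H$. By (7),

$$|g_ix|=d_H(g_i^{-1},x)\ge|g_i|+|x|-2(m+M).$$

So every vertex of a geodesic from $g_i$ to $g_ix$ has length at least $|g_ix|-|x|\ge|g_i|-2(m+M)$. This bound tends to infinity and does not depend on $x$. By (7), $g_ix\to a$ uniformly on $Y\cap H$. By density, the same holds on $Y$.

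*Cocompactness on pairs.* Let $Z$ be the closure in $\overline H\times\overline H$ of $(H\times H)\setminus U_0$. It is compact and misses the diagonal. Given distinct $x,y\in\overline H$, choose $x_i\to x$ and $y_i\to y$ with $x_i,y_i\in H$. For some $m$ we have $(x_i,y_i)\notin U_m$ for all large $i$. After passing to a subsequence, a single element $g$ lies in every $\Sigma(x_i,y_i)$. Then $1\in\Sigma(g^{-1}x_i,g^{-1}y_i)$, so $(g^{-1}x,g^{-1}y)\in Z$.

Thus $\overline H$ is a Bowditch compactification. By (F2), $H$ is hyperbolic relative to the stabilisers $Q_i$ of finitely many parabolic points $p_i$, one from each orbit.

### 4.2. The boundary map

Let $\eta>0$ and suppose $\rho(\varphi x,\varphi y)\ge\eta$. By Lemma 5(i), some $v\in\operatorname{Hull}\{\varphi x,\varphi y\}$ has $|v|\le R(\eta)$. By (6), some $g\in H$ has $d(\varphi g,v)\le D$. Hence $g\in\Sigma(x,y)$ and $|\varphi g|\le R(\eta)+D$.

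By (5), $\varphi$ is finite-to-one. So $|g|\le m$ for some $m$ independent of $x$ and $y$, and $(x,y)\notin U_m$. This shows that $\varphi$ is uniformly continuous. It therefore extends to a continuous map $\overline\varphi:\overline H\to\overline G$. Since $\varphi$ is finite-to-one and the points of $G$ are isolated, $\overline\varphi$ sends boundary points to boundary points.

### 4.3. Parabolic points

Fix $p=p_i$ and $Q=Q_i$. The subgroup $Q$ is infinite and quasiconvex. Take longer and longer geodesics between elements of $Q$, translate their midpoints by $Q$ into a fixed ball, and pass to a limit. This gives a bi-infinite geodesic $\gamma$ in a bounded neighbourhood of $Q$. Since $Q$ accumulates only at $p$, (7) shows that both ends of $\gamma$ converge to $p$.

Let $h\in H$ and $x\in hQ$. Put $\xi=\overline\varphi(hp)$ and $y_t=\varphi(x\gamma(t))$. Then $y_t\to\xi$ as $t\to\pm\infty$.

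Let $v\in\operatorname{Hull}\{y_0,\xi\}$. For large $t$, the point $v$ lies in both $\operatorname{Hull}\{y_0,y_t\}$ and $\operatorname{Hull}\{y_0,y_{-t}\}$. By (6) there are $s\le0\le s'$ such that $y_s$ and $y_{s'}$ are both within $D$ of $v$. By (5), $s'-s\le M$. Therefore

$$\operatorname{Hull}\{y_0,\xi\}\subset N_{D+LM}(y_0). \tag{8}$$

By Lemma 5(ii), $\xi$ is not conical. So it is parabolic, which completes the proof of (a).

Write $\xi=g\xi_j$, where $\xi_j$ is the parabolic point of $P_j$. The group $P_j$ acts cocompactly on $\overline G\setminus\{\xi_j\}$. So there is $u\in gP_j$ with

$$\rho_u(y_0,\xi)=\rho(u^{-1}y_0,\xi_j)\ge\eta_0,$$

where $\eta_0>0$ depends only on $\rho$ and the family $\{P_j\}$. By Lemma 5(i) and (8),

$$d(\varphi x,gP_j)\le L|\gamma(0)|+D+LM+R(\eta_0).$$

This bound does not depend on $h$ or $x$, and there are finitely many $Q_i$. This proves (b).

### 4.4. Relative quasiconvexity

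By [GP2, Theorem A], a set $Y\subset G$ is relatively quasiconvex if, for every $\eta>0$, the set $\{v:\operatorname{diam}_{\rho_v}Y>\eta\}$ lies in a bounded neighbourhood of $Y$. That paper uses a particular metric $\rho$, but by compactness the choice does not matter. For $Y=\varphi(H)$, Lemma 5(i) and (6) give the bound $R(\eta)+D$. This proves (c) and completes the proof of Theorem 1. ∎

### 4.5. Proof of Proposition 3

Let $G$ be the fundamental group of a closed hyperbolic $3$-manifold, with no peripheral subgroups. Let $X=\mathbb H^3$ and $f(t)=e^{-t}$.

In the ball model centred at the base point, the Euclidean length element at hyperbolic distance $t$ from the centre is $ds/(2\cosh^2(t/2))\le 2e^{-t}ds$. The space $\overline G$ is the closure of the orbit in the closed ball. Hence $f$ is admissible.

In the upper half-space model, place $\mathbb Z^2$ on the horosphere of height $1$. There

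$$2\log\|x-y\|\le d(x,y)=2\operatorname{arcsinh}\bigl(\|x-y\|/2\bigr)\le\|x-y\|.$$

Let $\varphi$ send each point to a nearest orbit point. It moves points a bounded distance, so it is Lipschitz and $\Delta_\varphi(2n)=O(e^n)$.

The boundary $\partial G$ has no parabolic points. So (a) would make $\mathbb Z^2$ hyperbolic relative to the empty family, that is, word-hyperbolic. This is false. ∎

## 5. Proof of Theorem 4

The notation of this section is independent of Sections 3 and 4.

The group $\Gamma$ is generated by a subgroup $P$ and one more element $s_0$. It contains elements $s_k=s_{k-1}p_ks_{k-1}^{-1}$, with $p_k\in P$, that centralise larger and larger finite subgroups of $P$. This rules out relative hyperbolicity. Nevertheless, $\Gamma/P$ carries a non-constant function whose gradient decays exponentially.

The use of an increasing chain of finite groups is inspired by Dunwoody's inaccessible group [Du]. The recursion for $s_k$ is modelled on the one in the proofs of the Shimizu and Jørgensen inequalities.

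### 5.1. The group

Let $F_0<F_1<\cdots$ be the standard chain with $F_k=(\mathbb Z/2)^k$, and let $F=\bigcup_kF_k$. Define

$$S=\langle F,s_0,s_1,s_2,\dots\mid [s_k,z]=1\text{ for }k\ge1,\ z\in F_{k-1}\rangle.$$

This is a multiple HNN extension of $F$. For $k\ge1$ put

$$B_k=F_{k-1}\times\langle s_k\rangle,\qquad p_k=s_{k-1}^{-1}s_ks_{k-1},\qquad N_k=2^{3^k}.$$

Let $C\le S$ be generated by $F$ and all the subgroups $s_{k-1}^{-1}B_ks_{k-1}$, $k\ge1$. It is countable and contains every $p_k$.

We use the Higman–Neumann–Neumann embedding with control of lengths; compare [Ol].

**Lemma 9.** *Let $g_1,g_2,\dots$ list all elements of a group $C$, with repetitions allowed. Then $C$ embeds in a finitely generated group $P_0$ in which $g_i$ has length at most $4\log_2i+4$.*

*Proof.* List the elements $v_1,v_2,\dots$ of the free group on $a,b$ in order of non-decreasing length. Then $|v_i|\le\log_2 i$. In the free group $\Phi$ on $a,b,x$, the elements $u_i=v_ixv_i^{-1}$ freely generate a subgroup. So do the elements $g_iu_i$ of $C*\Phi$, since they project to the $u_i$. Let

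$$P_0=\langle C*\Phi,\ t\mid tu_it^{-1}=g_iu_i\text{ for all }i\rangle.$$

This HNN extension contains $C$. Since $g_i=tu_it^{-1}u_i^{-1}$, it is generated by $a,b,x,t$, and the length bound follows. ∎

Apply Lemma 9 to a list whose odd positions enumerate $C$, and whose even positions run in turn through the finite sets

$$E_k=F_k\cup\{p_k^n:|n|\le N_k\},\qquad k=1,2,\dots$$

We have $|E_1|+\dots+|E_k|\le4kN_k$, so the elements of $E_k$ have length $O(3^k)$ in $P_0$. Define

$$P=P_0\times\mathbb Z,\qquad \Gamma=P*_CS.$$

Both $P$ and $S$ embed in $\Gamma$. Since $F\le P$ and $s_k=s_{k-1}p_ks_{k-1}^{-1}$, the group $\Gamma$ is generated by $s_0$ and the five generators of $P$. Let $|\cdot|$ denote the corresponding word length.

The inequality $|s_k|\le2|s_{k-1}|+O(3^k)$ gives $|s_k|=O(3^k)$. Also $s_k^n=s_{k-1}p_k^ns_{k-1}^{-1}$. So there is a constant $A$ such that

$$|z\,s_k^n\,z'|\le A\,3^k\qquad(k\ge1,\ \ z,z'\in F_k,\ \ |n|\le N_k). \tag{9}$$

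### 5.2. The group is not relatively hyperbolic

Suppose that $\Gamma$ is hyperbolic relative to a finite family of proper subgroups. Finite members of the family can be discarded. We use two standard facts.

- An element of infinite order that is not conjugate into a peripheral subgroup has virtually cyclic centraliser [Os2].
- If $Q$ is a conjugate of a peripheral subgroup and $g\notin Q$, then $Q\cap gQg^{-1}$ is finite [Os1].

The orders of these finite intersections are uniformly bounded. This is also well known, and we recall the argument. Each intersection fixes two distinct points of the Bowditch compactification. After conjugation, the pair lies in a fixed compact set of pairs of distinct points. So it suffices to show that only finitely many torsion elements fix both points of a pair in that set.

Otherwise there are distinct torsion elements $g_i$ fixing points $x_i\to x$ and $y_i\to y$, with $x\ne y$. Pass to a convergence subsequence, with attracting point $a$ and repelling point $b$. A limit of fixed points that differs from $b$ must equal $a$. Hence $\{a,b\}=\{x,y\}$, and $a\ne b$. For large $i$, the element $g_i$ then maps a closed neighbourhood of $a$ onto a proper subset of itself. So $g_i$ has infinite order, a contradiction.

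Now let $\tau$ generate the central factor $\mathbb Z$ of $P$. Its centraliser contains $\mathbb Z^2$, so $\tau$ lies in a conjugate $Q$ of a peripheral subgroup. For $g\in P$, the intersection $Q\cap gQg^{-1}$ contains $\langle\tau\rangle$. Hence $P\le Q$.

Since $s_k$ centralises $F_{k-1}\le P$, the intersection $Q\cap s_kQs_k^{-1}$ has at least $2^{k-1}$ elements. By the uniform bound, $s_k\in Q$ for large $k$.

If $s_k\in Q$ and $k\geq1$, then the infinite-order element $s_k=s_{k-1}p_ks_{k-1}^{-1}$ lies in $Q\cap s_{k-1}Qs_{k-1}^{-1}$. Hence $s_{k-1}\in Q$. By downward induction $s_0\in Q$, so $Q=\Gamma$. This contradiction proves Theorem 4(a).

By Stallings' theorem, a finitely generated group with more than one end splits over a finite subgroup, and is then hyperbolic relative to proper subgroups. So $\Gamma$ is one-ended.

### 5.3. A system of difference equations

**Proposition 10.** *There are $\lambda\in(0,1)$ and functions $\omega_k:\Gamma\to\mathbb R$, $k\ge0$, such that $\omega_0(1)=1$ and, for all $g\in\Gamma$:*

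*(i) $\omega_k(gz)=\omega_k(g)$ for $z\in F_k$;*

*(ii) $\omega_k(g)=\omega_{k-1}(g)-\omega_{k-1}(gs_k)$ for $k\ge1$;*

*(iii) $|\omega_0(g)|\le2\lambda^{|g|}$.*

*Proof.* Let $S_+=\langle F,s_1,s_2,\dots\rangle$, so that $S=S_+*\langle s_0\rangle$. Conditions (i) and (ii) only relate elements of the same left coset of $S_+$. We set every $\omega_k$ equal to zero outside $S_+$.

*The tree.* By its presentation, $S_+$ is the fundamental group of the ray of groups with consecutive vertex groups

$$F_0,\ B_1,\ F_1,\ B_2,\ F_2,\ B_3,\ \dots,$$

in which both edges at $B_k$ carry the group $F_{k-1}$. Let $T$ be its Bass–Serre tree. Call a vertex $gF_k$ a *point of level $k$*, and a vertex $gB_k$ a *block of level $k$*. Points of level $0$ are the elements of $S_+$.

The neighbours of the block $gB_k$ are the pairwise distinct points

$$x_n=gs_k^nF_{k-1}\quad(\text{lower neighbours}),\qquad y_n=gs_k^nF_k\quad(\text{upper neighbours}),$$

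for $n\in\mathbb Z$. Changing the representative $g$ only shifts the index $n$. A point of level $k-1$ is adjacent to *exactly one* block of level $k$, because the edge group equals its vertex group $F_{k-1}$. Its other neighbours, if any, are blocks of level $k-1$.

Write $\omega_k(g)=\omega(gF_k)$. A solution of (i) and (ii) on $S_+$ is then the same as a function $\omega$ on the points of $T$ that satisfies, at every block,

$$\omega(y_n)=\omega(x_n)-\omega(x_{n+1})\qquad(n\in\mathbb Z). \tag{10}$$

*The construction.* Root $T$ at the point $1$ of level $0$, and put $\omega(1)=1$. We extend $\omega$ outwards. Consider a block of level $k$ whose parent point has value $a$. Choose the representative $g$ so that the parent is $x_0$ or $y_0$. Put $\psi(n)=\max\{0,\,1-|n|/N_k\}$.

- If the parent is $x_0$, put $\omega(x_n)=a\psi(n)$ for all $n$.
- If the parent is $y_0$, put $\omega(x_n)=a\psi(n)$ for $n\le0$, and $\omega(x_n)=0$ for $n>0$.

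Define $\omega(y_n)$ by (10). In both cases the parent keeps the value $a$. Every point other than the root is the child of exactly one block. So $\omega$ is well defined and satisfies (10) at every block.

At a block of level $k$ whose parent has value $a$, the construction gives the following bounds:

- each lower child has $|\omega|\le|a|$;
- each upper child has $|\omega|\le|a|/N_k$;
- each child with index $|n|>N_k$ has $\omega=0$.

*The decay.* Let $g\in S_+$ have $\omega_0(g)\ne0$. Consider the geodesic in $T$ from the root to the point $g$. Let $u_k$ be the number of blocks of level $k$ that it leaves through an upper neighbour. Let $d_k$ be the number that it leaves through a lower neighbour. Put $u_0=1$ and $U=\sum_{k\ge1}3^ku_k$. The bounds above give

$$|\omega_0(g)|\le\prod_{k\ge1}N_k^{-u_k}=2^{-U}. \tag{11}$$

We claim that $d_k\le u_{k-1}$ for all $k\ge1$. The geodesic projects to a closed walk in the ray, which crosses each edge equally often in the two directions. So $d_k$ is also the number of steps from a point of level $k-1$ to a block of level $k$.

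For $k=1$, only the first step can be of this kind, because points of level $0$ are leaves. For $k\ge2$, the point in question has only one neighbouring block of level $k$, and the geodesic does not backtrack. So the preceding step came from a block of level $k-1$, and it is counted by $u_{k-1}$. This proves the claim.

All points on the geodesic have non-zero value. So at each block of level $k$, the geodesic passes from a neighbour of index $0$ to a neighbour of index $n$ with $|n|\le N_k$. By (9), any elements of these two cosets are at distance at most $A3^k$ in $\Gamma$. Summing over the blocks,

$$|g|\le A\sum_{k\ge1}3^k(u_k+d_k)\le A\sum_{k\ge1}3^k(u_k+u_{k-1})=A(4U+3).$$

Together with (11), this gives (iii) with $\lambda=2^{-1/(4A)}$. ∎

### 5.4. A function on $\Gamma/P$

We define a right action of $\Gamma$ on $\Gamma\times\mathbb R$. Put

$$(g,t)\cdot p=(gp,t)\quad(p\in P),\qquad (g,t)\cdot s_k=(gs_k,\ t+\omega_k(g))\quad(k\ge0).$$

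The first formula defines an action of $P$, and in particular of $F$. By Proposition 10(i), the bijection given by $s_k$ commutes with the action of $F_{k-1}$. So we also obtain an action of $S$.

We check that these two actions agree on $C$. In the first coordinate both are right multiplication. So it suffices to show that the generators of $C$, acting through $S$, preserve the second coordinate.

This is clear for $F$. For $s_{k-1}^{-1}bs_{k-1}$, it means that $(g,t)\cdot bs_{k-1}$ and $(g,t)\cdot s_{k-1}$ always have the same second coordinate. For $b\in F_{k-1}$, this is Proposition 10(i). For $b=s_k$, it reads

$$\omega_k(g)+\omega_{k-1}(gs_k)=\omega_{k-1}(g),$$

which is Proposition 10(ii). These elements $b$ generate $B_k$.

The two actions therefore combine to give an action of $\Gamma=P*_CS$. Define $h:\Gamma\to\mathbb R$ by $(1,0)\cdot g=(g,h(g))$. Then

$$h(gp)=h(g)\quad(p\in P),\qquad h(gs_0)-h(g)=\omega_0(g).$$

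In particular, $h=0$ on $P$ and $h=1$ on $s_0P$.

### 5.5. The Floyd boundary

By Proposition 10(iii), there is a constant $A'$ such that adjacent vertices $g,g'$ of the Cayley graph satisfy

$$|h(g)-h(g')|\le A'\lambda^{|g|}. \tag{12}$$

Word metrics are bi-Lipschitz equivalent. So (12) holds for every finite generating set, after changing $A'$ and $\lambda<1$.

Let $f$ be a Floyd function with $f(t)\ge\mathrm{const}\cdot\lambda^t$. By (12), $h$ is Lipschitz for $\delta_f$. It therefore extends continuously to the compact Floyd completion.

Fix $y\in[0,1]$. The sets $P$ and $s_0P$ are infinite, and $\Gamma$ is one-ended. So for each $m$ some path joins $P$ to $s_0P$ outside the ball of radius $m$ about $1$. Along this path, $h$ goes from $0$ to $1$ in steps of size at most $A'\lambda^m$. Hence there is $g_m\in\Gamma$ with $|g_m|>m$ and $|h(g_m)-y|\le A'\lambda^m$.

A subsequence of $(g_m)$ converges to a point of the Floyd boundary at which $h=y$. Thus $h$ takes every value in $[0,1]$ on the Floyd boundary, which is therefore uncountable. This proves Theorem 4(b). ∎

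## References

[BDM] J. Behrstock, C. Druţu, L. Mosher, *Thick metric spaces, relative hyperbolicity, and quasi-isometric rigidity*, Math. Ann. 344 (2009), 543–595.

[DM] S. Das, M. Mj, *Controlled Floyd separation and non relatively hyperbolic groups*, arXiv:1408.0879.

[Dr] C. Druţu, *Relatively hyperbolic groups: geometry and quasi-isometric invariance*, Comment. Math. Helv. 84 (2009), 503–546.

[Du] M. J. Dunwoody, *An inaccessible group*, in Geometric Group Theory, Vol. 1, LMS Lecture Note Ser. 181 (1993), 75–78.

[Ge1] V. Gerasimov, *Expansive convergence groups are relatively hyperbolic*, Geom. Funct. Anal. 19 (2009), 137–169.

[Ge2] V. Gerasimov, *Floyd maps for relatively hyperbolic groups*, Geom. Funct. Anal. 22 (2012), 1361–1399.

[GP1] V. Gerasimov, L. Potyagailo, *Quasi-isometric maps and Floyd boundaries of relatively hyperbolic groups*, J. Eur. Math. Soc. 15 (2013); arXiv:0908.0705.

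[GP2] V. Gerasimov, L. Potyagailo, *Quasiconvexity in relatively hyperbolic groups*, J. Reine Angew. Math. 710 (2016); arXiv:1103.1211.

[Ka] A. Karlsson, *Free subgroups of groups with nontrivial Floyd boundary*, Comm. Algebra 31 (2003), 5361–5376.

[Le] I. Levcovitz, *Thick groups have trivial Floyd boundary*, arXiv:1811.12694.

[MS] J. M. Mackay, A. Sisto, *Maps between relatively hyperbolic spaces and between their boundaries*, arXiv:2012.11902.

[Ol] A. Yu. Olshanskii, *On subgroup distortion in finitely presented groups*, Sb. Math. 188 (1997).

[OOS] A. Yu. Olshanskii, D. Osin, M. Sapir, *Lacunary hyperbolic groups*, Geom. Topol. 13 (2009), 2051–2140.

[Os1] D. Osin, *Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems*, Mem. Amer. Math. Soc. 179 (2006), no. 843.

[Os2] D. Osin, *Elementary subgroups of relatively hyperbolic groups and bounded generation*, Internat. J. Algebra Comput. 16 (2006), 99–118.

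[Ya] A. Yaman, *A topological characterisation of relatively hyperbolic groups*, J. Reine Angew. Math. 566 (2004), 41–89.

[Y] W. Yang, *Peripheral structures of relatively hyperbolic groups*, arXiv:1101.2990.
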